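# Birational superrigidity of smooth weighted Fano hypersurfaces

Claude

*Autonomous unpublished manuscript*

## (with appendix on weighted complete intersections)

**Abstract.** We prove that every smooth weighted Fano hypersurface of index one and dimension at least three is birationally superrigid. This settles the codimension one case of a conjecture of Pukhlikov, with no generality assumption and in any characteristic. Over $\mathbb C$, we also prove the conjecture in each fixed codimension for all sufficiently large dimensions.

**Contents.** 0. Introduction. 1. Formulation of the superrigidity theorems. 2. Maximal singularities and derivatives. 3. Weights of a valuation. 4. Bounds on multiplicities and degrees of derivatives. 5. Exclusion of maximal singularities. 6. Appendix.

## 0. Introduction

This paper concerns the birational geometry of smooth Fano varieties of index one in weighted projective spaces. Birational superrigidity was discovered by Iskovskikh and Manin for quartic threefolds (see [IM]). After work of many authors (see [Ko]), it was established by de Fernex [dF] for all smooth complex hypersurfaces of index one and dimension at least three in ordinary projective space. Zhuang [Zh] proved it for ordinary complete intersections of index one, codimension $r$ and dimension at least $10r$.

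Pukhlikov [P3, Conjecture 1] conjectured that a smooth Fano complete intersection of index one in a *weighted* projective space is birationally rigid in dimension at least four, and superrigid in dimension at least five. For hypersurfaces with nontrivial weights, the closest results known to us concern finite covers of $\mathbb P^n$. They treat double spaces (Iskovskikh [Is], Pukhlikov [P1]), cyclic triple spaces (Cheltsov [Ch]), and covers of higher degree under generality assumptions (Pukhlikov [P4]). As soon as two weights exceed one, the anticanonical system has base points and no longer defines such a cover.

Our principal result (Theorem 1.0.1) proves the conjecture for all weighted hypersurfaces. We start from two divisors which vanish to high order along a valuation, and differentiate products of their equations until the derivatives cut out a set of small dimension. We estimate the degrees of these derivatives and the order of vanishing that is lost. The two estimates contradict Bézout's theorem. The argument takes place in positive characteristic, where the Cartier operator supplies both estimates, and characteristic zero follows by reduction.

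*Remark.* Differentiating sections in order to shrink their base locus is a well-known device; see, e.g., [EKL]. Our local inequality (Proposition 3.2.1) is related to those of [dFEM1], [dFEM2] and [DP]. Lemma 4.1.1 adapts the residual intersection method of [P2] and [Su] to weighted spaces. The appendix follows the strategy of [Zh].

Section 1 states the theorems. Section 2 reduces them to an inequality for valuations and recalls the derivatives that we use. Section 3 contains the local estimates and Section 4 the global ones. They are combined in Section 5. In the appendix we treat higher codimension.

## 1. Formulation of the superrigidity theorems

The ground field $\Bbbk$ is algebraically closed. Let $z_0,\dots,z_N$ be variables of positive integer weights $a_0,\dots,a_N$. Let
$$X=\{F_1=\dots=F_r=0\}\subset\mathbb P(a_0,\dots,a_N)$$
be a complete intersection of dimension $n=N-r\ge3$, where $\deg F_j=d_j$. As usual we exclude linear cones, so $d_j\ne a_i$ for all $i,j$.

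We call $X$ a *smooth weighted complete intersection* if

- its affine cone is smooth away from the origin, and
- at each point of $X$, the weights of the nonzero coordinates have greatest common divisor one.

Over $\mathbb C$ this is the usual class of smooth well formed complete intersections (see [PS]). The *index* of $X$ is $\sum a_i-\sum d_j$.

A *Mori fibre space* is a morphism $Y\to T$ of normal projective varieties with connected fibres, such that $Y$ is $\mathbb Q$-factorial and terminal, $\dim T<\dim Y$, the relative Picard number is one, and $-K_Y$ is relatively ample. We call $X$ *birationally superrigid* if every birational map from $X$ to the total space of a Mori fibre space is an isomorphism.

**(1) Weighted hypersurfaces.**

**Theorem 1.0.1.** *Let $X$ be a smooth weighted hypersurface of index one and dimension $n\ge3$, in any characteristic. Then:*

*(a) $X$ is birationally superrigid, and in particular $\operatorname{Bir}(X)=\operatorname{Aut}(X)$.*

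*(b) $X$ is not ruled, and in particular it is not rational.*

**(2) Weighted complete intersections.**

**Theorem 1.0.2.** *Let $X$ be a smooth complex weighted complete intersection of index one, dimension $n$ and codimension $r$. If*
$$n\ge 17\,r\,\bigl(\log_2(n+r+2)\bigr)^2,$$
*then $X$ is birationally superrigid and not ruled.*

*Remarks.* (1) Theorem 1.0.1 applies to every smooth cover
$$y^e+A_1y^{e-1}+\dots+A_e=0$$
of $\mathbb P^n$, where $\deg A_i=ia$ and $(e-1)a=n\ge 3$.

(2) We do not settle the conjecture for $r\ge2$ outside the range of Theorem 1.0.2.

## 2. Maximal singularities and derivatives

### 2.1. Preliminary setup

From now on $X$ is a smooth weighted complete intersection of index one. Put $R=\Bbbk[z]/(F_1,\dots,F_r)$ and $\widehat X=\operatorname{Spec}R\setminus\{0\}$.

Near each point of $X$ there is an invertible Laurent monomial of degree one. Hence $\widehat X\to X$ is a locally trivial $\mathbb G_m$-bundle, $X$ is smooth, and $H=\mathcal O_X(1)$ is an ample line bundle. The ring $R$ is a complete intersection of dimension at least four which is regular away from the origin, so it is factorial [Gr, XI, 3.14]. Thus
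$$\operatorname{Pic}X=\mathbb ZH,\qquad H^0(X,jH)=R_j,\qquad K_X=-H,\qquad H^n=\frac{\prod d_j}{\prod a_i}.$$

Denote by $y_1,\dots,y_s$ the variables of weight greater than one, and by $b_1\le\dots\le b_s$ their weights. Set $b_0=1$. Let $\mathrm{Bs}\subset X$ be the common zero set of the variables of weight one. We use the convention $\dim\emptyset=-1$.

Suppose that $r=1$, and write $F=F_1$, $d=d_1$. The coordinate point of $y_i$ is not on $X$, so $F$ contains a pure power of $y_i$ and $b_i\mid d$. Every coordinate line meets $X$, so the $b_i$ are pairwise coprime. Moreover,
$$n=d-1+s-\sum_{i=1}^s b_i,\qquad \dim \mathrm{Bs}=\max(1,s)-2.\tag{1}$$

We use two standard facts on multiplicities.

- The multiplicity of a Cohen–Macaulay local ring with residue field $\Bbbk$ is the least colength of a parameter ideal. It is attained by general linear combinations of generators of the maximal ideal.
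- (Bézout.) Take sections of $L^{e_1},\dots,L^{e_c}$, with $L$ ample, on a projective scheme of pure dimension $c$. The intersection multiplicities at their isolated common zeros add up to at most $e_1\cdots e_c\,L^c$. This follows from [Fu, Chapter 12] after replacing the sections by powers.

### 2.2. The Noether–Fano principle

Let $E$ be a prime divisor on a normal variety with a birational morphism to $X$. We denote its valuation by $v_E$ and its log discrepancy by $A(E)$. Sections of line bundles are evaluated in local trivializations. Consider the following property:

$(*)$ *For all coprime $f_1,f_2\in R_m$, $m>0$, and every exceptional prime divisor $E$ over $X$,*
$$\min\{v_E(f_1),v_E(f_2)\}\le m\,(A(E)-1).$$

The next lemma is classical (see [Ko]). We include its proof to show that resolution of singularities is not needed.

**Lemma 2.2.1.** *If $(*)$ holds, then $X$ is birationally superrigid and not ruled.*

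*Proof.* Let $\phi:X\dashrightarrow Y$ be birational, with $g:Y\to T$ a Mori fibre space. Choose a very ample divisor $M=-aK_Y+g^*L$, where $a>0$ and $L$ is very ample on $T$ (zero if $T$ is a point). The transform of $|M|$ is a subsystem of some $|mH|$ without fixed components.

Let $W$ be the normalized graph of $\phi$, with projections $\sigma$ to $X$ and $\rho$ to $Y$. By $(*)$, the divisor $K_W+\frac1m\rho^*M$ is $\mathbb Q$-linearly equivalent to an effective one. Push it to $Y$ and intersect with a general curve in a general fibre of $g$. This gives $a\ge m$.

Since $Y$ is terminal, $K_W=\rho^*K_Y+Q$, where $Q\ge0$ contains every $\rho$-exceptional divisor. Pushing $K_W+\frac1a\rho^*M$ to $X$, we get
$$\Bigl(\frac ma-1\Bigr)H\sim_{\mathbb Q}\sigma_*Q+\frac1a\,\sigma_*\rho^*g^*L .$$
Both terms on the right are effective, so both vanish. Therefore $T$ is a point and $\phi$ contracts no divisor.

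Thus $\phi$ is an open immersion on an open set $X^\circ$ whose complement has codimension at least two. A divisor in $Y\setminus\phi(X^\circ)$ would be ample and disjoint from the image of a complete curve in $X^\circ$, which is impossible. So $\phi$ is an isomorphism in codimension one. It identifies the ample classes $mH$ and $M$, and hence is an isomorphism.

Finally, suppose that $X$ is birational to $W=T\times\mathbb P^1$. Shrink $T$ so that it is smooth and $W\to X$ is a morphism. Apply $(*)$ to the transform of a pencil $M$ pulled back from $T$. Then $K_W+\frac1mM$ is $\mathbb Q$-linearly equivalent to an effective divisor. But it has degree $-2$ on the fibres over $T$. ∎

**Lemma 2.2.2.** *Let $S\subset X$ be the centre of $E$, and let $x$ be a general closed point of $S$. There is a prime divisor $E'$ with centre $x$ such that $A(E')=A(E)+\dim S$ and $v_{E'}\ge v_E$ on $\mathcal O_{X,x}$.*

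*Proof.* Shrink the model $W$ carrying $E$ so that $W$ and $E$ are smooth and $K_{W/X}=(A(E)-1)E$. A component of the reduced fibre of $E\to S$ over $x$ has codimension $\dim S+1$ in $W$. Take for $E'$ the exceptional divisor of the blow-up at its generic point. ∎

### 2.3. Hasse derivatives and the Cartier operator

Let $u=(u_1,\dots,u_l)$ be étale coordinates on an open subset of a smooth variety. The *Hasse derivatives* are defined by the Taylor expansion
$$f(u+T)=\sum_\alpha(\partial^{(\alpha)}f)\,T^\alpha .$$
Those with $|\alpha|\le j$ form a basis of the differential operators of order at most $j$. Expanding $T^\gamma=((u+T)-u)^\gamma$ in $T^\gamma f(u+T)$ gives
$$\partial^{(\alpha)}f=\sum_{\delta\le\gamma}\binom\gamma\delta(-u)^{\gamma-\delta}\,\partial^{(\alpha+\gamma)}(u^\delta f).\tag{2}$$

Assume that $\operatorname{char}\Bbbk=p>0$, and let $q$ be a power of $p$. Write $du=du_1\wedge\dots\wedge du_l$. The iterated Cartier operator on rational top forms is
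$$\mathcal C_q(g\,du)=\bigl(\partial^{(q-1,\dots,q-1)}g\bigr)^{1/q}du .$$
It does not depend on the coordinates, takes regular forms to regular forms, and satisfies $\mathcal C_q(h^q\eta)=h\,\mathcal C_q(\eta)$ (see [BK, §1.3]).

Apply this at the generic point of a prime divisor $E$ on a normal model. We get $\operatorname{ord}_E\mathcal C_q(\eta)\ge\lfloor\operatorname{ord}_E(\eta)/q\rfloor$, and hence
$$\operatorname{ord}_E\mathcal C_q(\eta)+1\ \ge\ \frac{\operatorname{ord}_E\eta+1}{q}.\tag{3}$$

## 3. Weights of a valuation

In this section $\operatorname{char}\Bbbk=p>0$. Fix a prime divisor over $X$ whose centre is a closed point $x$. Let $v$ be its valuation and $A$ its log discrepancy, and put $\mathcal O=\mathcal O_{X,x}$.

### 3.1. The loss under differentiation

**Definition 3.1.1.** The *loss* of $v$ is the least $w\in[0,\infty]$ such that
$$v(Df)\ge v(f)-jw$$
for all nonzero $f\in\mathcal O$, all $j\ge1$, and all differential operators $D$ on $\mathcal O$ of order at most $j$.

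The *weights* of $v$ with respect to local parameters $u_1,\dots,u_n$ are
$$w_i=\sup\Bigl\{\tfrac1j\bigl(v(f)-v(\partial_i^{(j)}f)\bigr)\ \Big|\ j\ge1,\ \ 0\ne f\in\Bbbk[u_i,\dots,u_n]\Bigr\}.$$

Taking $f=u_i$, we see that $w_i\ge1$.

*Remark.* Any system of local parameters can be reordered so that $w_1=w$. Indeed, polynomials in $u$ are dense in $\mathcal O$ for the adic topology, and $\partial^{(\alpha)}=\prod_i\partial_i^{(\alpha_i)}$. So $w$ is the largest of the $n$ suprema obtained by letting $f$ range over all of $\Bbbk[u_1,\dots,u_n]$ in the formula for $w_i$. We put first a parameter for which this supremum is largest.

**Lemma 3.1.2.** $w_1+\dots+w_n\le A$.

*Proof.* Fix $i$, and write $\partial=\partial_i$. Let $f\in\Bbbk[u_i,\dots,u_n]$ be a polynomial for which
$$\omega_i:=\max_{j\ge1}\tfrac1j\bigl(v(f)-v(\partial^{(j)}f)\bigr)$$
is positive, and let $j_i$ be the largest index attaining the maximum. It suffices to show that $\sum\omega_i\le A$ for any such choices of $f$, one for each $i$.

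Consider the polynomial
$$P(T)=\frac{f(u_i+T)}{f}-1 .$$
Its coefficient of $T^j$ has value at least $-j\omega_i$. Equality holds for $j=j_i$ and fails for $j>j_i$. Hence the coefficient of $T^{\nu j_i}$ in $P^\nu$ has value exactly $-\nu j_i\omega_i$.

Let $q$ be a large power of $p$. Take $\nu=\lfloor(q-1)/j_i\rfloor$ and put $J=\nu j_i$, so that $q-j_i\le J\le q-1$. By the binomial theorem, the coefficient just considered is an integral combination of the quotients $\partial^{(J)}(f^a)/f^a$. So some power $h$ of $f$ satisfies
$$v(\partial^{(J)}h)\le v(h)-J\omega_i .$$
By (2), there is an element $h'=u_i^\delta h$ with
$$v(\partial^{(q-1)}h')\le v(\partial^{(J)}h)\le v(h')-J\omega_i .$$

Put $g_i=h'/\partial^{(q-1)}h'$. The denominator lies in $\Bbbk[u_i^q,u_{i+1},\dots,u_n]$, and $\partial^{(q-1)}$ is linear over the fraction field of this ring. Therefore
$$g_i\in\Bbbk(u_i,\dots,u_n),\qquad \partial_i^{(q-1)}g_i=1,\qquad v(g_i)\ge(q-j_i)\,\omega_i .$$

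Let $g=g_1\cdots g_n$. Apply $\partial_1^{(q-1)},\dots,\partial_n^{(q-1)}$ to $g$ in this order. Since $g_i$ does not involve $u_1,\dots,u_{i-1}$, the result is $1$. Thus $\mathcal C_q(g\,du)=du$.

The form $du$ has order $A-1$ along our divisor. So (3) gives $qA\ge v(g)+A$, and
$$\sum_i(q-j_i)\,\omega_i\le(q-1)A .$$
Divide by $q$ and let $q\to\infty$. ∎

**Corollary 3.1.3.** $1\le w\le A-n+1$.

### 3.2. A lower bound for multiplicities

**Proposition 3.2.1.** *Let $g_1,\dots,g_k$ be a regular sequence in the maximal ideal of $\mathcal O$, where $2\le k\le n$. Let $\mu$ be the multiplicity of $\mathcal O/(g_1,\dots,g_k)$. Then*
$$v(g_1)\cdots v(g_k)\ \le\ \mu\,w\left(\frac{A-n+k-w}{k-1}\right)^{k-1}.$$

*Proof.* Choose local parameters so general that any $n-k$ of them generate an ideal of colength $\mu$ in $\mathcal O/(g_1,\dots,g_k)$. Order them so that $w_1=w$.

Put $B=\Bbbk[u_{k+1},\dots,u_n]$. For real $\lambda$, set
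$$\ell(\lambda)=\dim B/\{v\ge\lambda\},\qquad L(\lambda)=\dim\mathcal O/\{v\ge\lambda\}.$$
The function $\ell$ vanishes exactly for $\lambda\le0$ and has polynomial growth. We claim that
$$\sum_{\alpha\in\mathbb N^k}\ell\Bigl(\lambda-\sum\alpha_iw_i\Bigr)\ \le\ L(\lambda)\ \le\ \mu\sum_{\alpha\in\mathbb N^k}\ell\Bigl(\lambda-\sum\alpha_iv(g_i)\Bigr).\tag{4}$$

*The first inequality.* If $f\in\Bbbk[u_i,\dots,u_n]$ has degree $j$ in $u_i$, then its leading coefficient is $\partial_i^{(j)}f$, and $v(f)\le v(\partial_i^{(j)}f)+jw_i$. Now let $f=\sum c_\alpha u_1^{\alpha_1}\cdots u_k^{\alpha_k}$ be nonzero, with $c_\alpha\in B$. By iteration, its lexicographically largest exponent $\alpha$ satisfies
$$v(f)\le v(c_\alpha)+\sum\alpha_iw_i .$$
Let each $c_\alpha$ range over a linear complement of $\{v\ge\lambda-\sum\alpha_iw_i\}$ in $B$. All nonzero polynomials obtained in this way have value less than $\lambda$.

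*The second inequality.* Lift a basis of $\mathcal O/(g_1,\dots,g_k,u_{k+1},\dots,u_n)$ to elements $\epsilon_1,\dots,\epsilon_\mu$. The Artinian ring $\mathcal O/\{v\ge\lambda\}$ is spanned by the products $\epsilon_jg^\alpha c$ with $c\in B$. Such a product vanishes when $v(c)\ge\lambda-\sum\alpha_iv(g_i)$. This proves (4).

Multiply (4) by $\exp(-\theta\lambda)$, where $\theta>0$, and integrate over $\lambda$. The Laplace transform of $\ell$ is finite and positive, so it cancels:
$$\prod_{i\le k}\bigl(1-\exp(-\theta w_i)\bigr)^{-1}\le\mu\prod_{i\le k}\bigl(1-\exp(-\theta v(g_i))\bigr)^{-1}.$$
Letting $\theta\to0$, we get $\prod v(g_i)\le\mu\,w_1\cdots w_k$.

By Lemma 3.1.2 and the bounds $w_i\ge1$, we have $w_2+\dots+w_k\le A-n+k-w$. The inequality of arithmetic and geometric means completes the proof. ∎

## 4. Bounds on multiplicities and degrees of derivatives

Fix coprime $f_1,f_2\in R_m$. For $c=1,2$, put
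$$Z_c=\{f_1=\dots=f_c=0\}\subset X,\qquad B_c=\{y\in Z_c\mid \operatorname{mult}_yZ_c>m^c\}.$$
In §§4.1–4.2 the characteristic is arbitrary.

Let $\hat y\in\widehat X$ lie over $y\in Z_c$. Let $z'$ be a set of $n+1$ of the variables which are étale coordinates at $\hat y$. For $e=(e_1,\dots,e_c)\in(\Bbbk^{n+1})^c$, substitute
$$z'=z'(\hat y)+t_1e_1+\dots+t_ce_c$$
in the Taylor expansions of $f_1,\dots,f_c$. Denote by $\lambda(\hat y,e)$ the colength of the resulting ideal in $\Bbbk[[t_1,\dots,t_c]]$.

The function $\lambda$ is upper semicontinuous, and its minimum over $e$ is $\operatorname{mult}_yZ_c$. In particular $B_c$ is closed.

### 4.1. The locus of high multiplicity

**Lemma 4.1.1.** $\dim B_c\le cr+\dim\mathrm{Bs}$.

*Proof.* Suppose not. Cutting by general very ample divisors, we find an irreducible projective variety $S\subset B_c\setminus \mathrm{Bs}$ of dimension $cr$. Let $\mu>m^c$ be the least multiplicity of $Z_c$ at a point of $S$.

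Choose a smooth dense open set $S^\circ\subset S$ on which some variable of weight one, say $z_0$, does not vanish, and over which fixed variables $z'$ are étale coordinates. Lift $S^\circ$ to $\widehat X$ by the condition $z_0=1$.

(1) **Choice of vector fields.** Let $\Xi$ be the space of polynomial vector fields $\xi=\sum\xi^i\,\partial/\partial z_i$, with $\xi^i$ homogeneous of degree $a_i-1$. At a point where some variable of weight one is nonzero, the evaluation map $\Xi\to\Bbbk^{N+1}$ is surjective. Hence
$$I=\{(y,\xi_1,\dots,\xi_c)\in S\times\Xi^c\mid(\xi_jF_i)(y)=0\ \text{ for all }i,j\}$$
is a vector bundle over $S$, and $\dim I=\dim\Xi^c$.

The projection $I\to\Xi^c$ is surjective, since $cr$ forms of positive degree have a common zero on $S$.

Let $\xi_j'$ denote the $z'$-components of $\xi_j$. On the fibre of $I$ over $y\in S^\circ$, the vectors $\xi'_j(\hat y)$ take arbitrary values. So the conditions
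$$y\in S^\circ,\qquad\lambda(\hat y,\xi'(\hat y))=\mu\tag{5}$$
define a dense open subset of $I$. Its complement does not dominate $\Xi^c$.

Fix general $\xi_1,\dots,\xi_c$. Then the set $\Sigma=S\cap\{\xi_jF_i=0\text{ for all }i,j\}$ is finite and nonempty, and all its points satisfy (5).

(2) **The residual scheme.** Introduce variables $t_1,\dots,t_c$ of weight one, and set
$$z^{(j)}=z+t_1\xi_1(z)+\dots+t_j\xi_j(z),\qquad G_{ij}=\frac{F_i(z^{(j)})-F_i(z^{(j-1)})}{t_j}.$$
The $G_{ij}$ are homogeneous polynomials, and $G_{ij}|_{t=0}=\xi_jF_i$.

The projective cone over $S$ in $\mathbb P(a_0,\dots,a_N,1,\dots,1)$ has dimension $cr+c$, and $\mathcal O(1)$ is an ample line bundle on it. Let $T$ be the subscheme of this cone defined by the $cr$ equations $G_{ij}=0$. Since $T\cap\{t=0\}$ is supported on $\Sigma$, the scheme $T$ has pure dimension $c$.

At the points of $\Sigma$, the scheme $T$ is a local complete intersection. Therefore
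$$\deg T=\sum_{y\in\Sigma}\delta_y>0,\qquad\delta_y=\operatorname{length}\mathcal O_{T,y}/(t).$$

Represent the $f_i$ by homogeneous polynomials, and put $\phi_i=f_i(z^{(c)})$. These are forms of degree $m$. We will show that
$$\operatorname{length}\mathcal O_{T,y}/(\phi_1,\dots,\phi_c)=\mu\,\delta_y\qquad(y\in\Sigma).\tag{6}$$
Bézout's inequality then gives $\mu\deg T\le m^c\deg T$, a contradiction.

(3) **The local computation.** Let $\Lambda=\widehat{\mathcal O}_{S,y}$, so that $\widehat{\mathcal O}_{T,y}=\Lambda[[t]]/(G)$. Let $\psi_i\in\Lambda[[t]]$ be the Taylor expansion of $f_i$ along $S^\circ$ with increment $\sum t_j\xi_j'$.

On $T$ we have $F_i(z^{(c)})=0$ for all $i$, so $z^{(c)}$ maps a neighbourhood of $y$ in $T$ to $\widehat X$. Since $z'$ is étale, it follows that $\phi_i\equiv\psi_i\pmod{(G)}$.

Consider $M=\Lambda[[t]]/(\psi_1,\dots,\psi_c)$. By (5) and Nakayama's lemma for complete rings, $M$ is generated by $\mu$ elements as a $\Lambda$-module. Hence $M$ is a complete intersection of pure dimension $cr$, and its rank over $\Lambda$ is at most $\mu$.

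The ideal $(t)$ is a minimal prime of $M$. The length of $M$ at this prime is the generic value of $\lambda(\,\cdot\,,\xi'(\cdot))$ on $S^\circ$, which is at least $\mu$. So $(t)$ is the only minimal prime, and the length there equals $\mu$.

The associativity formula for multiplicities now gives
$$\operatorname{length}M/(G)=e(G;M)=\mu\,e(G;\Lambda)=\mu\,\delta_y .$$
This is (6). ∎

### 4.2. The multiplicity at a point

For the rest of Section 4, assume that $r=1$. Put
$$\kappa=\frac d{b_s}\quad\text{if }s\le3,\qquad\qquad\kappa=d^{\,s}\quad\text{if }s\ge4 .$$

**Lemma 4.2.1.** *Let $g_1,\dots,g_k\in R$ be homogeneous elements which vanish at $x\in X$ and form a regular sequence there. Then*
$$\operatorname{mult}_x\{g_1=\dots=g_k=0\}\le\kappa\prod\deg g_i .$$

*Proof.* Suppose that $e_1,\dots,e_n$ are positive integers with the following property: the forms of degree $e_i$ vanishing at $x$ have a common zero set of dimension less than $i$ at $x$.

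Add to the $g_i$ general such forms of degrees $e_{n-k},\dots,e_1$. Then $x$ becomes an isolated zero, so the multiplicity is at most $H^ne_1\cdots e_n\prod\deg g_i$. It remains to choose the $e_i$.

Suppose that $x\notin\mathrm{Bs}$, and work in a chart $z_0=1$ with $a_0=1$. For $0\le j<s$, the forms of degree $b_j$ vanishing at $x$ fix all affine coordinates except possibly $y_{j+1},\dots,y_s$. Since $F$ contains a pure power of $y_s$, their zero set on $X$ has dimension less than $s-j$ at $x$. So we take $e_{s-j}=b_j$, and $e_i=1$ for $i>s$. This gives $H^n\prod e_i=d/b_s$.

Suppose that $x\in\mathrm{Bs}$. By (1) we can take $e_i=1$ for $i\ge s-1$. There is an index $l<s$ with $y_l(x)\ne0$. Let $j_1<\dots<j_{s-2}$ be the indices other than $l$ and $s$.

The forms of degree $b_lb_{j_\nu}$ vanishing at $x$ include powers of all variables of weight one. For suitable constants $c_j$, they also include
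$$y_l^{\,b_{j_\nu}-b_j}\bigl(y_j^{b_l}-c_jy_l^{b_j}\bigr),\qquad j=j_1,\dots,j_\nu .$$
Their zero set on $X$ has dimension at most $s-2-\nu$ at $x$. So we take $e_{s-1-\nu}=b_lb_{j_\nu}$, which gives $H^n\prod e_i=(d/b_s)\,b_l^{\,s-3}\le\kappa$. ∎

### 4.3. Derivatives on the cone

Assume that $\operatorname{char}\Bbbk=p>0$, and fix $x\in X$. Choose a variable $z_l$ such that $J=\partial F/\partial z_l$ does not vanish at $x$. The other variables $z'$ are étale coordinates on $\{J\ne0\}\subset\widehat X$. The corresponding Hasse derivatives are homogeneous operators of nonpositive degree on $R[1/J]$.

One bounds the degrees of derivatives on an embedded variety by clearing Jacobian denominators (cf. [BGMW, §5]). In characteristic $p$ the power of $J$ that is needed can be bounded in terms of the largest entry of $\alpha$, rather than $|\alpha|$.

**Lemma 4.3.1.** *Let $q$ be a power of $p$. If all $\alpha_i<q$, then $J^q\partial^{(\alpha)}R\subset R$.*

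*Proof.* The form $dz'/J$ generates the canonical sheaf of $\widehat X$. For $g\in R$, the form $\mathcal C_q(g\,dz')$ is regular on $\widehat X$, so it equals $h\,dz'/J$ with $h\in R$. Thus
$$J^q\,\partial^{(q-1,\dots,q-1)}g=h^q\in R .$$
The general case follows from (2). ∎

Let $q>m$, and let $j$ be the largest integer with $(j+1)m<2q$. Denote by $\mathcal G_q$ the set of nonzero elements of the form
$$J^q\,\partial^{(\alpha)}\bigl(f_1^{\,i}f_2^{\,j-i}\bigr),\qquad 0\le i\le j,\quad\max_\nu\alpha_\nu<q,\quad|\alpha|<2q .$$

**Lemma 4.3.2.**

*(1) The elements of $\mathcal G_q$ are homogeneous elements of $R$ of degree at most $q(d+1)$.*

*(2) Their common zeros in $X\cap\{J\ne0\}$ lie in $B_2$.*

*(3) Let $v$ be a divisorial valuation with centre $x$ and loss $w$. Suppose that $v(f_1),v(f_2)\ge m\tau$, where $\tau\ge 0$. Then $v(g)\ge2q(\tau-w)-2m\tau$ for all $g\in\mathcal G_q$.*

*Proof.* (1) Use Lemma 4.3.1, together with $\deg J\le d-1$ and $jm<2q$.

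(2) Let $y\notin B_2$ with $J(y)\ne0$. If $y\notin Z_2$, take $\alpha=0$. Otherwise choose $e$ with $\lambda(\hat y,e)\le m^2$, and let $\mathfrak a\subset\Bbbk[[t_1,t_2]]$ be the parameter ideal generated by the images of $f_1,f_2$.

The $F$-pure threshold of $\mathfrak a$ is
$$\operatorname{fpt}(\mathfrak a)=\lim_{Q}\ \frac1Q\max\{\nu\mid\mathfrak a^\nu\not\subset(t_1^Q,t_2^Q)\},$$
where $Q$ runs through the powers of $p$. By [TW, Proposition 4.5], the multiplicity of $\mathfrak a$ is at least $4/\operatorname{fpt}(\mathfrak a)^2$. Hence $\operatorname{fpt}(\mathfrak a)\ge2/m$.

Suppose that $\mathfrak a^j\subset(t_1^q,t_2^q)$. Since $\mathfrak a$ has two generators,
$$\mathfrak a^{(j+1)Q}\subset(\mathfrak a^{[Q]})^j\subset(t_1^{qQ},t_2^{qQ}).$$
This gives $\operatorname{fpt}(\mathfrak a)\le(j+1)/q<2/m$, a contradiction.

So the image of some $f=f_1^{\,i}f_2^{\,j-i}$ is not in $(t_1^q,t_2^q)$. A Taylor monomial maps into this ideal if it has an exponent at least $q$, or total degree at least $2q$. Therefore $(\partial^{(\alpha)}f)(\hat y)\ne0$ for some $\alpha$ in the range defining $\mathcal G_q$.

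(3) Trivialize $H$ near $x$ by a Laurent monomial of degree one. On sections of a fixed degree, $J^q\partial^{(\alpha)}$ then becomes a differential operator on $\mathcal O_{X,x}$ of order at most $|\alpha|$. Hence $v(g)\ge jm\tau-2qw$. Finally, $jm\ge2q-2m$. ∎

## 5. Exclusion of maximal singularities

We now prove Theorem 1.0.1. By Lemma 2.2.1, it suffices to verify $(*)$. Put $\beta=\max(1,s)$. Lemma 4.1.1 and (1) give
$$\dim B_1\le\beta-1,\qquad\dim B_2\le\beta .$$

### 5.1. The main inequality

**Proposition 5.1.1.** *Suppose that $\operatorname{char}\Bbbk=p>0$ and that $(*)$ fails. Then, for every integer $k$ with $2\le k\le n-\beta$,*
$$\kappa>4(k-1)\left(\frac{2(k-1)}{d+1}\right)^{k-2}.\tag{7}$$

*Proof.* Let $f_1,f_2,E$ violate $(*)$, and put
$$\tau=\tfrac1m\min\{v_E(f_1),v_E(f_2)\}>A(E)-1 .$$
Let $S$ be the centre of $E$, so that $\dim S\le n-2$.

**Step 1. Reduction to a point.** Take a general point $x\in S$ and a divisor $E'$ as in Lemma 2.2.2. Let $v$, $A$ and $w$ be the valuation, log discrepancy and loss of $E'$. Then $v(f_i)\ge m\tau$. By Corollary 3.1.3,
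$$w\le A(E)+\dim S-n+1\le A(E)-1<\tau .$$

If $x\notin B_1$, then some derivative of $f_1$ of order at most $m$ is a unit at $x$. This would give $v(f_1)\le mw<m\tau$. Hence $S\subset B_1$, and $\dim S\le\beta-1$. Consequently
$$A-n+k\le A(E)+\dim S-\beta\le A(E)-1<\tau.\tag{8}$$

**Step 2. Cutting by derivatives.** Take $q$ so large that
$$\theta_q:=\frac{2q(\tau-w)-2m\tau}{q(d+1)}>0 .$$
By Lemma 4.3.2, each $g\in\mathcal G_q$ vanishes at $x$ and satisfies $v(g)\ge\theta_q\deg g$.

Raise these elements to powers of a common degree $M$, and let $V\subset R_M$ be the span of the powers. Then $v\ge\theta_qM$ on $V$, and the base locus of $V$ near $x$ lies in $B_2$.

Since $\dim B_2\le n-k$, general elements $g_3,\dots,g_k\in V$ extend $f_1,f_2$ to a regular sequence at $x$.

**Step 3. Comparison of the bounds.** Apply Proposition 3.2.1 and Lemma 4.2.1 to this sequence. After cancelling $m^2M^{k-2}$, we get
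$$\tau^2\theta_q^{\,k-2}\le\kappa\,w\left(\frac{A-n+k-w}{k-1}\right)^{k-1}.$$
Let $q\to\infty$, and then use (8) and the inequality $w(\tau-w)\le\tau^2/4$:
$$\tau^2\left(\frac{2(\tau-w)}{d+1}\right)^{k-2}<\kappa\,\frac{w(\tau-w)^{k-1}}{(k-1)^{k-1}}\le\frac{\kappa\,\tau^2}{4}\cdot\frac{(\tau-w)^{k-2}}{(k-1)^{k-1}} .$$
This is (7). ∎

### 5.2. Verification of the numerical conditions

We show that (7) fails for some admissible $k$.

**Case 1: $\kappa\le4$.** Here $s\le2$, and (7) fails for $k=2$. We only have to check that $n\ge\beta+2$. This is clear for $s\le1$.

For $s=2$, formula (1) gives $n\ge(b_1-1)(b_2-1)$. This is at least $4$ unless $(b_1,b_2)=(2,3)$. In the latter case $n=d-4$ is even, so again $n\ge4$.

In the remaining cases $\kappa\ge5$, and we take $k=n-\beta$.

**Case 2: $s=0$.** Now $\kappa=d=n+1$ and $k-1=n-2$. The right side of (7) equals $16/3>5$ for $n=4$, and $432/49>6$ for $n=5$. For $n\ge6$ it is at least $4(n-2)>n+1$.

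**Case 3: $1\le s\le3$.** By (1), $k-1=d-2-\sum b_i$. We claim that $d\ge2\sum b_i+5$. Recall that $d=\kappa b_s$.

- For $s=1$, we have $d\ge5b_1\ge2b_1+6$.
- For $s=2$, we have $d\ge5b_2\ge4b_2+3\ge2(b_1+b_2)+5$.
- For $s=3$, we have $b_1+b_2\le b_1b_2\le\kappa$. Also $\kappa\ge6$ and $b_3\ge5$, so
$$d-2\kappa-2b_3=(\kappa-2)(b_3-2)-4\ge8 .$$

Thus $2(k-1)\ge d+1$, and the right side of (7) is at least $2(d+1)>\kappa$.

**Case 4: $s\ge4$.** Coprimality gives $b_s\ge7$ and $d/b_s\ge30$, so $d\ge210$. Moreover,
$$\sum b_i\le \frac d{b_s}+b_s\le\frac d7+\frac d{30}.$$
It follows that $k-2\ge\frac45(d+1)$. The right side of (7) therefore exceeds $(8/5)^{4d/5}>2^{d/2}$. On the other hand, $2^s\le d$, so
$$\kappa=d^{\,s}\le2^{(\log_2d)^2}<2^{d/2}.$$

This proves $(*)$ in positive characteristic.

### 5.3. Characteristic zero

Suppose that $(*)$ fails in characteristic zero. After shrinking a model, we obtain a smooth variety $W$, a birational morphism $\sigma:W\to X$, and a smooth prime divisor $E\subset W$ such that
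$$K_{W/X}=aE,\qquad\sigma^*\operatorname{div}(f_i)\ge lE\quad(i=1,2),\qquad a\ge1,\quad l>ma .$$

Spread these data out over a finitely generated subring of $\Bbbk$. Over a dense open subset of its spectrum, the geometric fibres retain the following properties:

- $X$ is a smooth weighted hypersurface, and $f_1,f_2$ are coprime;
- $W$ and $E$ are smooth and irreducible, and $\sigma$ is birational;
- the displayed relations hold.

A closed point of this open set gives a violation of $(*)$ in positive characteristic. This contradiction completes the proof of Theorem 1.0.1. ∎

## 6. Appendix. Weighted complete intersections

We prove Theorem 1.0.2. As in [Zh], we compare two estimates for the colength of a multiplier ideal on a slice through a point. Isolating a point may now require forms of large degree, for which the space of all sections on $X$ is too large. We use instead the Hilbert polynomial of the multiplier subscheme, which is determined by small twists.

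The following results are used.

- Nadel vanishing, and inversion of adjunction for smooth divisors in smooth varieties (see [La, Chapter 9]).
- An ideal of finite colength at a point of a smooth $k$-fold, with log canonical threshold $c$, has multiplicity at least $(k/c)^k$ and colength at least $(k/c)^k/k!$ [dFEM2].
- If a smooth well formed Fano weighted complete intersection in $\mathbb P(a_0,\dots,a_N)$ is not an intersection with a linear cone, then all $a_i\le N+1$ [PS].

Put $\Lambda=\log_2(N+2)\ge2$. By the last result, $d_j\le(N+1)^2$. Since $H^n\ge1$, we have $2^s\le\prod a_i\le\prod d_j$, and hence $s\le2r\Lambda$. Set
$$\beta=2r+s\le3r\Lambda,\qquad l=\beta+2+s\le5r\Lambda+2 .$$
The hypothesis $n\ge17r\Lambda^2$ implies that $l<n$.

Suppose that $f_1,f_2,E$ violate $(*)$, and define $\tau$ as in §5.1. Choose a rational number $c<2$ with $c\tau\ge2(A(E)-1)$. Let
$$\mathcal J=\mathcal J\bigl((f_1,f_2)^{c/m}\bigr)$$
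be the multiplier ideal, and let $\Sigma$ be the subscheme that it defines.

At a point outside $B_2$, the restriction of $(f_1,f_2)$ to a general smooth surface has log canonical threshold at least $2/m$. By inversion of adjunction, $\Sigma$ is supported in $B_2$. So $\dim\Sigma\le\beta$, by Lemma 4.1.1. Also,
$$v_E(\mathcal J)\ge\lfloor c\tau\rfloor-(A(E)-1)\ge A(E)-1\ge1 .$$
Thus the centre $S$ of $E$ lies in $\Sigma$. Choose $x\in S$ and $E'$ as in Lemma 2.2.2.

**Lemma 6.0.1.** *For any $h_1,\dots,h_l$ in the maximal ideal of $\mathcal O_{X,x}$, the colength of $\mathcal J+(h_1,\dots,h_l)$ is at least $2^{n-l-1}$.*

*Proof.* We may assume that the colength is finite. It does not increase under a general linear perturbation of the $h_i$. So we may also assume that the $h_i$ are part of a system of local parameters. They define a smooth germ $Y$ of dimension $k=n-l$. Now
$$v_{E'}(\mathcal J)+\sum v_{E'}(h_i)\ge A(E)-1+l>A(E)+\dim S=A(E').$$
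By inversion of adjunction, $\mathcal J|_Y$ has log canonical threshold at most one. Its colength is therefore at least $k^k/k!\ge2^{k-1}$. ∎

**Lemma 6.0.2.** *There are forms $h_1,\dots,h_l$ vanishing at $x$ such that $\Sigma\cap\{h_1=\dots=h_l=0\}$ is finite, of length at most $(N+2)^{4\beta+2}$.*

*Proof.* Choose a variable $z$ which does not vanish at $x$, of weight one if possible, and let $a$ be its weight. Take $\beta+2$ general forms of degree one vanishing at $x$. Add the $s$ forms $y_j^{\,a}-c_jz^{b_j}$, with the constants $c_j$ chosen so that they vanish at $x$. (One of these may be zero.)

Since $\dim\Sigma\le\beta$, the common zeros on $\Sigma$ of the first group are zeros of all forms of degree one vanishing at $x$. Together with the second group, these conditions leave finitely many points. Put
$$L=1+\sum\deg h_i,\qquad\text{so that}\qquad \beta+1\le L\le(N+2)^3 .$$

For $j\ge1$, the class $jH-K_X-cH$ is ample. The vanishing theorems of Nadel and Kodaira show that $H^i(\mathcal O_\Sigma(j))=0$ for $i>0$, and that $R_j\to H^0(\mathcal O_\Sigma(j))$ is surjective. So the Hilbert polynomial $\chi$ of $\Sigma$ satisfies
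$$0\le\chi(j)=h^0(\mathcal O_\Sigma(j))\le\dim R_j\le(N+2)^j\qquad(j\ge1).$$

Consider the Koszul complex of $h_1,\dots,h_l$ on $\mathcal O_\Sigma(L)$. Its terms are sums of sheaves $\mathcal O_\Sigma(j)$ with $j\ge1$, and its homology sheaves have finite support. None of these sheaves has higher cohomology. Hence $H^0(\mathcal O_\Sigma(L))$ surjects onto the sections over $\Sigma\cap\{h=0\}$, and the length in question is at most $\chi(L)$.

The polynomial $\chi$ has degree at most $\beta$. Lagrange interpolation at $1,\dots,\beta+1$ gives
$$\chi(L)\le(\beta+1)\,L^{\beta}\,(N+2)^{\beta+1}\le(N+2)^{4\beta+2}.$$
∎

The two lemmas yield $n-l-1\le(4\beta+2)\Lambda$. Therefore
$$n\le12r\Lambda^2+5r\Lambda+2\Lambda+3<17r\Lambda^2,$$
contrary to the hypothesis. So $(*)$ holds, and Theorem 1.0.2 follows from Lemma 2.2.1. ∎
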